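# Computing the Shannon capacity of a graph is PSPACE-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is PSPACE-hard to decide, given a graph $G$ and an integer $k$, whether the Shannon capacity of $G$ is at least $k$. To our knowledge, this problem was not previously known to be NP-hard. The same result holds for the fractional Haemers bound over $\mathbb F_2$. We also prove that every graph parameter lying between the independence number and this bound is NP-hard to compute. This includes the broadcast rate of index coding on undirected graphs. The main tool converts an exponentially long refutation of a Boolean constraint system into a fractional Haemers representation of a graph of polynomial size.

## 1. Introduction

The Shannon capacity of a graph is $\Theta(G)=\lim_m\alpha(G^m)^{1/m}$, where $\alpha$ is the independence number and $G^m$ is the $m$-th strong power [Sh]. General upper bounds include those of Lovász [Lo] and Haemers [Ha], the linear programming refinement of Hu, Tamo and Shayevitz [HTS], and the fractional Haemers bound [Bl, BC]. A basic question behind this work is whether any efficiently computable expression can equal $\Theta$.

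### Previous results

Alon and Lubetzky [AL] showed that no fixed number of powers suffices to approximate $\Theta$. They remarked that the problem "is not even known to be NP-hard (although it seems plausible that it is in fact much harder)". They also asked whether comparing $\Theta(G)$ with a given number is decidable, a question still listed as open in 2026 [IRCR].

Hardness is known for related parameters that involve no limit over block lengths. These include $\alpha$, Haemers' minimum rank [Pe, CH], and a one-shot entanglement-assisted capacity [BMZ]. We know of no earlier hardness result for $\Theta$ itself, even for exact computation.

For the broadcast rate $\beta(G)$ of index coding, Blasiak, Kleinberg and Lubetzky [BKL] gave a polynomial-time test for $\beta(G)=2$. We know of no earlier NP-hardness result for $\beta$ on undirected graphs.

### New results

Let $\mathcal H(G)$ be the fractional Haemers bound over $\mathbb F_2$, defined in Section 2. It is denoted $\mathrm{minrk}_f^{\mathbb F_2}$ in [HTS]. Below, $N$ is the number of vertices of $G$, and hardness is under polynomial-time many-one reductions.

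**Theorem 1.** *Fix $\varepsilon>0$. Given a graph $G$ and an integer $k$, it is PSPACE-hard to distinguish between*
$$\Theta(G)=\mathcal H(G)=k\qquad\text{and}\qquad \Theta(G)\le\mathcal H(G)\le k-2^{-N^\varepsilon}.$$

Thus computing $\Theta$ to $O(N^\varepsilon)$ bits is PSPACE-hard. Moreover, unless NP = PSPACE, neither the true statements "$\Theta(G)\ge k$" nor the true statements "$\Theta(G)<k$" all have polynomial-size, efficiently checkable certificates.

**Theorem 2.** *Fix $\varepsilon>0$. Given a graph $G$ and a cover of its vertices by $k$ cliques, it is NP-hard to distinguish between*
$$\alpha(G)=k\qquad\text{and}\qquad \mathcal H(G)\le k-2^{-N^\varepsilon}.$$
*Hence every parameter between $\alpha$ and $\mathcal H$, including $\beta$, is NP-hard to compute.*

The gaps in these theorems are small. We do not prove hardness of constant-factor approximation, and decidability remains open.

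### Method

A reduction from satisfiability must bound all powers of a graph using only the fact that a formula is unsatisfiable. Bounds with short certificates cannot do this unless NP = coNP. The fractional Haemers bound allows matrix blocks of arbitrary size, and we use blocks of exponential size. We build them in three steps.

1. A refutation gives a pigeonhole contradiction expressed by polynomials of degree four over $\mathbb F_2$.
2. This gives locally defined row and column vectors whose matrix of inner products is triangular, with three levels.
3. We remove the off-diagonal entries while keeping the saving in dimension. This is the key step, since a Haemers representation requires orthogonality in both directions.

Several ingredients are borrowed. Our graph is a version of the conflict graph of [FGLSS]. Step 1 uses two sign-reversing involutions, as in the involution principle [GM]. The language of contexts comes from the study of contextuality [AB]. Section 5 uses a product with an orthogonality graph, in the spirit of [ADRSW].

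## 2. The transfer theorem

Write $\mathbb F=\mathbb F_2$. An *$(r,d)$-representation* of $G$ assigns matrices $R_v\in\mathbb F^{d\times r}$ and $C_v\in\mathbb F^{r\times d}$ to the vertices so that
$$R_vC_v=I_d,\qquad R_uC_v=0\quad\text{for distinct nonadjacent }u,v.$$
The bound $\mathcal H(G)$ is the infimum of $r/d$ over all representations.

We use the following standard facts [Sh, BC, BKL, HTS], where $+$ denotes disjoint union:

- $\alpha\le\Theta\le\mathcal H$ and $\alpha\le\beta\le\mathcal H$.
- $\mathcal H$ is at most the clique cover number.
- $\mathcal H(G+G')\le\mathcal H(G)+\mathcal H(G')$ and $\Theta(G+G')\ge\Theta(G)+\Theta(G')$.

A *system* $\Phi$ consists of a set $X$ of $\nu$ Boolean variables, a nonempty list of subsets of $X$ called *contexts*, and a list of clauses. Each clause forbids one assignment to a set of one, two or three variables lying in a context. An assignment is *valid on* $S\subseteq X$ if it satisfies every clause whose variables all lie in $S$.

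Call $S\subseteq X$ *small* if $|S|\le16$ and $S$ lies in a context. Let $k_\Phi$ be the number of small sets, including the empty set.

The graph $G_\Phi$ has a vertex $(S,x)$ for each small set $S$ and each $x\in\mathbb F^S$ that is valid on $S$. Two vertices are adjacent if their assignments disagree on a common variable. This graph can be constructed in polynomial time. The vertices with a given $S$ form a clique, so $\mathcal H(G_\Phi)\le k_\Phi$.

An *elementary function* is a function $\mathbb F^X\to\mathbb Z$ of the form
$$a\mapsto\pm\mathbf 1[a|_\kappa=x],$$
where $\kappa$ is a context and $x\in\mathbb F^\kappa$ is not valid on $\kappa$. A *refutation of length $L$* is a list of $L$ elementary functions whose sum is a positive constant.

**Theorem 3 (transfer theorem).** *If $\Phi$ has a refutation of length $L$, then*
$$\mathcal H(G_\Phi)\le k_\Phi-(6\cdot8^\nu L)^{-9}.$$

The point is that a refutation may involve entire contexts, while each vertex of $G_\Phi$ involves at most 16 variables.

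## 3. Proof of the transfer theorem

Fix a refutation of length $L$. We identify each function $\mathbb F^X\to\mathbb F$ with its unique multilinear polynomial, and write $a^T=\prod_{i\in T}a_i$. Thus $a^Sa^T=a^{S\cup T}$.

### 3.1 A pigeonhole contradiction of degree four

**Lemma 4.** *There are finite sets $Q\subsetneq P$ with $|P|\le2^{\nu+1}L$, sets of variables $V_p\subseteq W_p$ for $p\in P$, and a $Q\times P$ matrix $Y$ of polynomials, with the following properties.*

*(a) Each $W_p$ lies in a context.*

*(b) The entry $Y_{qp}$ has degree at most four and involves only variables of $V_q$. If $Y_{qp}\ne0$, then $V_q\subseteq W_p$.*

*(c) We have $Y^{\mathsf T}Y=I+\operatorname{diag}(z_p)_{p\in P}$, where*
$$z_p=\sum_{U\subseteq W_p,\ |U|\le4}z_{p,U}.$$
*Each $z_{p,U}$ involves only variables of $U$ and vanishes at every assignment valid on $U$.*

**Proof.** We construct a set of *tokens*. Each token $\omega$ has a *label* $\lambda_\omega$, which is an affine function $\mathbb F^X\to\mathbb F$. The tokens are partitioned in two ways, into *blocks* and into *cells*.

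*Blocks.* For each term $(-1)^\eta\mathbf 1[a|_\kappa=x]$ of the refutation, create $2^{\nu-|\kappa|}$ blocks. Each has one token for every $T\subseteq\kappa$, labelled
$$\eta+\sum_{i\in T}(a_i+x_i).$$
The *variable set* of such a block is $\kappa$. The sum of $(-1)^{\lambda_\omega(a)}$ over the block is $2^{|\kappa|}(-1)^\eta\mathbf 1[a|_\kappa=x]$. Thus there are $2^\nu L$ tokens, and for some positive integer $\Delta$,
$$\sum_\omega(-1)^{\lambda_\omega(a)}=\Delta\quad\text{for all }a.\tag{1}$$

For each block, fix a clause inside $\kappa$ that $x$ violates. If $a$ satisfies this clause, let $i$ be its first variable with $a_i\ne x_i$. Define $\tau_a$ on the block by $T\mapsto T\triangle\{i\}$. This is an involution, and it flips the value of the label at $a$. If $a$ violates the clause, leave $\tau_a$ undefined on the block. On each block, $\tau_a$ depends on at most three variables.

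*Cells.* The characters of $\mathbb F^X$ are linearly independent over $\mathbb R$. By (1), the labels $\lambda$ and $1+\lambda$ therefore occur equally often when $\lambda$ is nonconstant. The label $0$ occurs $\Delta$ more times than the label $1$. So we can partition the tokens into pairs with complementary labels and $\Delta$ singletons labelled $0$.

We now separate the blocks from one another. For each pair $\{\omega,\omega'\}$, labelled $\lambda$ and $1+\lambda$, add three *buffer blocks* $\{\omega_j,\omega_j'\}$, $j=1,2,3$, with these same two labels. Replace the pair by a chain of four pairs:
$$\{\omega,\omega_1'\},\quad\{\omega_1,\omega_2'\},\quad\{\omega_2,\omega_3'\},\quad\{\omega_3,\omega'\}.$$
On a buffer block, $\tau_a$ always swaps the two tokens. Its variable set consists of the variables of $\lambda$. These lie in the variable sets of the original blocks at both ends of the chain.

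The cells are the resulting pairs and singletons. Let $P$ be the set of cells and $Q$ the set of pairs. Then $Q\subsetneq P$ and $|P|\le2^{\nu+1}L$.

Call two cells *neighbours* if some block meets both. Let $V_p$ be the union of the variable sets of the blocks meeting $p$. Let $W_p$ be the union of $V_q$ over all neighbours $q$ of $p$, including $p$.

For each cell $p$ there is an original block $B$ such that $p$ is either a singleton in $B$ or one of the two cells of a chain nearest to $B$. Every block meeting a neighbour of $p$ is then either $B$ or a buffer on a chain attached to $B$. So $W_p$ lies in the variable set of $B$, proving (a).

*The matrix.* Put
$$Y_{qp}(a)=\sum_{\omega\in p,\ \omega'\in q}(1+\lambda_\omega(a))\,\mathbf 1[\tau_a(\omega)=\omega'].$$
A term is nonzero only when $\omega$ and $\omega'$ lie in the same block. It then has degree at most $1+3$ and involves only that block's variables. This proves (b).

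Fix $a$. Every cell $p$ contains exactly one token $\omega$ with $\lambda_\omega(a)=0$. If $\tau_a(\omega)$ is undefined, column $p$ of $Y(a)$ is zero. Otherwise the label of $\tau_a(\omega)$ has value $1$, so this token lies in a pair $q$, and column $p$ is the unit vector at $q$.

Distinct cells give distinct unit vectors, because $\tau_a$ is injective and each pair has only one token of value $1$. Hence $Y^{\mathsf T}Y=I+\operatorname{diag}(z_p)$, where
$$z_p(a)=\sum_{\omega\in p}(1+\lambda_\omega(a))\,\mathbf 1[\tau_a(\omega)\text{ is undefined}].$$
Expand each $1+\lambda_\omega$ into monomials. Every resulting nonzero term is the indicator that a clause is violated, multiplied by at most one variable. Assign this term to the set $U$ consisting of the clause's variables and that variable, if present. This proves (c). ∎

### 3.2 A triangular family of vectors

A *scheme* consists of:

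- a finite acyclic directed graph $(J,E)$ and an integer $r<|J|$;
- a *scope* $\sigma(j)\subseteq X$ for each $j\in J$;
- a row vector $\rho_j(a)\in\mathbb F^{1\times r}$ and a column vector $\gamma_j(a)\in\mathbb F^{r\times1}$ for each $j$, both depending only on $a|_{\sigma(j)}$.

We require two properties.

**(S1)** If $(i,j)\notin E$ and $a$ is valid on both $\sigma(i)$ and $\sigma(j)$, then $\rho_i(a)\gamma_j(a)=\delta_{ij}$.

**(S2)** The union of the scopes along any directed path is small. A single vertex counts as a path.

The *size* of the scheme is $|J|$. Its *depth* is the largest number of arcs in a directed path.

**Lemma 5.** *There is a scheme of depth at most two and size at most $6\cdot8^\nu L$.*

**Proof.** Use the objects from Lemma 4. Let $J$ be the following set of formal indeterminates.

| Indeterminate | Range of indices | Scope |
|---|---|---|
| $s_{p,U}$ | $p\in P$, $U\subseteq W_p$, $\lvert U\rvert\le8$ | $U$ |
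| $u_{p,U,T}$ | $p,U$ as above, $T\subseteq U$, $\lvert T\rvert\le4$ | $T$ |
| $v_{q,S}$ | $q\in Q$, $S\subseteq V_q$, $\lvert S\rvert\le4$ | $S$ |

Then $|J|\le3\cdot4^\nu|P|\le6\cdot8^\nu L$. Define
$$M_q=\{(p,T):a^T\text{ occurs in }Y_{qp}\},\qquad Z_p=\{(U,T):a^T\text{ occurs in }z_{p,U}\}.$$
Consider the following linear forms in the indeterminates:
$$\begin{aligned}
b_{p,U}&=s_{p,U}+s_{p,\varnothing}\qquad(U\ne\varnothing),\\
f_{p,U,T}&=u_{p,U,T}+a^T(s_{p,U}+s_{p,T}),\\
g_{q,S}&=v_{q,S}+\sum_{(p,T)\in M_q}a^{S\cup T}s_{p,S\cup T},\\
h_q&=\sum_{(p,T)\in M_q}a^Ts_{p,T}\qquad(q\in Q).
\end{aligned}$$
All the indeterminates that appear exist, by Lemma 4(b). The number of forms is
$$r=|J|-|P|+|Q|<|J|.$$
Let $\gamma_j(a)$ be the column of coefficients of the indeterminate $j$ in these $r$ forms. By inspection, it depends only on the scope of $j$.

For each $i\in J$ we now give a linear combination of the forms, and let $\rho_i(a)$ be its row of coefficients. Then $\rho_i(a)\gamma_j(a)$ is the coefficient of $j$ in that combination. We use the convention $b_{p,\varnothing}=0$.

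For $i=u_{p,U,T}$, take
$$f_{p,U,T}+a^T(b_{p,U}+b_{p,T})=u_{p,U,T}.\tag{2}$$

For $i=v_{q,S}$, take
$$g_{q,S}+a^S\Big(h_q+\sum_{(p,T)\in M_q}f_{p,S\cup T,T}\Big)
=v_{q,S}+a^S\sum_{(p,T)\in M_q}u_{p,S\cup T,T}.\tag{3}$$

For $i=s_{p,U_0}$, take
$$\begin{aligned}
&b_{p,U_0}+\sum_{(q,S):\,(p,S)\in M_q}g_{q,S}+\sum_{(U,T)\in Z_p}f_{p,U,T}\\
&\quad=s_{p,U_0}+\sum_Uz_{p,U}(a)s_{p,U}
+\sum_{(q,S):\,(p,S)\in M_q}v_{q,S}+\sum_{(U,T)\in Z_p}u_{p,U,T}.
\end{aligned}\tag{4}$$

Identities (2) and (3) follow by substitution. To check (4), write $\langle\varphi\rangle_p=\sum_U\varphi_Ua^Us_{p,U}$ for a multilinear polynomial $\varphi=\sum_U\varphi_Ua^U$. This expression is $\mathbb F$-linear in $\varphi$. By Lemma 4(c), the $s$-terms in the sum of the $g$'s add up to
$$\sum_{p'}\big\langle(Y^{\mathsf T}Y)_{pp'}\big\rangle_{p'}=s_{p,\varnothing}+\langle z_p\rangle_p.$$
The $s$-terms in the sum of the $f$'s add up to
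$$\sum_Uz_{p,U}(a)s_{p,U}+\langle z_p\rangle_p.$$
Adding these two expressions and $b_{p,U_0}$ gives (4).

In each case, $\rho_i$ depends only on the scope of $i$.

Put an arc from $v_{q,S}$ to every $u$ listed on the right of (3). Put an arc from $s_{p,U_0}$ to every $u$ and $v$ listed on the right of (4). Property (S1) follows from (2)–(4), because $z_{p,U}(a)=0$ whenever $a$ is valid on the scope of $s_{p,U}$.

A directed path visits the types $s,v,u$ in that order, each at most once. So the depth is at most two, and the scopes along a path contain at most $8+4+4=16$ variables. If the path starts at $s_{p,U}$ or $u_{p,U,T}$, all its scopes lie in $W_p$. If it starts at $v_{q,S}$, they lie in $V_q\subseteq W_q$. Lemma 4(a) now gives (S2). ∎

### 3.3 Removing the arcs

**Lemma 6.** *A scheme of depth $t\ge1$ and size $m$ gives a scheme of depth at most $t-1$ and size at most $m^3$.*

**Proof.** Enlarge the space $\mathbb F^r$ to
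$$\mathbb F^{r'}=\mathbb F^r\oplus\bigoplus_{(i,j)\in E}\mathbb F^r.$$
Let $\pi_0,\pi_{ij}$ be the projections onto the summands, and let $\iota_0,\iota_{ij}$ be the inclusions. Keep the old indices and their scopes, but replace their vectors by
$$\rho_i'=\rho_i\Big(\pi_0+\sum_{j:(i,j)\in E}\pi_{ij}\Big),\qquad
\gamma_j'=\Big(\iota_0+\sum_{i:(i,j)\in E}\iota_{ij}\Big)\gamma_j.$$

For each arc $(i,j)$, add $r$ new indices with scope $\sigma(i)\cup\sigma(j)$. Their row vectors are the rows of $R_{ij}$, and their column vectors are the columns of $C_{ij}$, where
$$R_{ij}=\pi_{ij}+\gamma_j\rho_j'\in\mathbb F^{r\times r'},\qquad
C_{ij}=\iota_{ij}+\gamma_i'\rho_i\in\mathbb F^{r'\times r}.$$
Every vector depends only on its scope. The dimension and the number of indices both grow by $r|E|$, so the dimension is still smaller than the number of indices. The new size is at most $m+(m-1)m^2\le m^3$.

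We compute all inner products. In each line, assume that $a$ is valid on the scopes of the two factors. It is then valid on all subsets of those scopes. Since we work in characteristic two,
$$\begin{aligned}
\rho_i'\gamma_j'&=\big(1+\mathbf 1[(i,j)\in E]\big)\rho_i\gamma_j=\delta_{ij},\\
\rho_h'C_{ij}&=\delta_{hi}\rho_i+(\rho_h'\gamma_i')\rho_i=0,\\
R_{ij}\gamma_h'&=\delta_{jh}\gamma_j+\gamma_j(\rho_j'\gamma_h')=0,\\
R_{ij}C_{hl}&=\pi_{ij}C_{hl}+\gamma_j(\rho_j'C_{hl})
=\delta_{ih}\delta_{jl}I_r+\delta_{jh}\gamma_j\rho_j.
\end{aligned}$$

The only unwanted term is the last one, which occurs for consecutive arcs $(i,j)$ and $(j,l)$. Discard the old arcs. For each such consecutive pair, put an arc from every new index of $(i,j)$ to every new index of $(j,l)$. Then (S1) holds.

The old indices are now isolated. A directed walk with $e$ arcs among the new indices corresponds to a directed path with $e+1$ arcs in the old graph, with the same union of scopes. Thus the new graph is acyclic, satisfies (S2), and has depth at most $t-1$. ∎

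### 3.4 Completing the proof

Apply Lemma 6 at most twice to the scheme of Lemma 5. We obtain a scheme with no arcs and size $d\le(6\cdot8^\nu L)^9$.

For each small set $S$, add indices with scope $S$ until there are exactly $d$ of them. Give each added index its own new coordinate, with the corresponding unit row and unit column. Property (S1) is preserved. There are now $k_\Phi d$ indices, and the dimension is at most $k_\Phi d-1$.

For a vertex $v=(S,x)$ of $G_\Phi$, evaluate at $x$ the $d$ rows and $d$ columns whose indices have scope $S$. Let $R_v$ and $C_v$ be the resulting matrices. By (S1), $R_vC_v=I_d$.

If $u=(S',x')$ and $v=(S,x)$ are distinct and nonadjacent, then $S'\ne S$, and $x',x$ have a common extension to $X$. This extension is valid on both $S'$ and $S$, so (S1) gives $R_uC_v=0$.

Therefore $\mathcal H(G_\Phi)\le k_\Phi-1/d$, which proves Theorem 3. ∎

## 4. Proof of Theorem 2

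Regard a 3-CNF formula on $\nu$ variables as a system $\Phi$ with the single context $X$.

If $a$ satisfies the formula, the vertices $(S,a|_S)$ form an independent set, so $\alpha(G_\Phi)=k_\Phi$.

If the formula is unsatisfiable, the identity $\sum_{x\in\mathbb F^X}\mathbf 1[a=x]=1$ is a refutation of length $2^\nu$. Theorem 3 gives $\mathcal H(G_\Phi)\le k_\Phi-2^{-c_0\nu}$ for an absolute constant $c_0$.

Finally, add polynomially many isolated vertices so that $N^\varepsilon\ge c_0\nu$, and increase the threshold by the number added. ∎

## 5. Proof of Theorem 1

We reduce from the following problem, which is PSPACE-complete by a theorem of Gopalan, Kolaitis, Maneva and Papadimitriou [GKMP].

> Given a 3-CNF formula $\psi$ on $n$ variables and two solutions $s,t\in\{0,1\}^n$, decide whether $s$ and $t$ are joined by a path of solutions that changes one coordinate at each step.

PSPACE is closed under complement. We will map disconnected instances to the first case of Theorem 1, and connected instances to the second.

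### 5.1 A fixed auxiliary graph

Let $K$ have as vertices the pairs $(x,w)$ with $x\in\mathbb F^{3\times1}$, $w\in\mathbb F^{1\times3}$ and $wx=1$. Distinct vertices $(x,w)$ and $(x',w')$ are nonadjacent exactly when $wx'=w'x=0$. This is the universal graph for minimum rank three over $\mathbb F$ (see [BC]). Its definition gives $\mathcal H(K)\le3$.

A *frame* is an independent set of size three in $K$. Every invertible matrix $g$ gives a frame, by pairing the columns of $g$ with the corresponding rows of $g^{-1}$.

**Lemma 7.** *There is an integer $c\ge1$ such that, for any vertices $e,e'$ of $K$, there are integers $n_B$, indexed by the frames, with*
$$c(\mathbf 1_e-\mathbf 1_{e'})=\sum_Bn_B\mathbf 1_B,\qquad\sum_Bn_B=0.$$

**Proof.** The second equation follows from the first by summing coordinates. For the first, it suffices to show that the vectors $\mathbf 1_B$ span $\mathbb Q^{V(K)}$. So let $\varphi:V(K)\to\mathbb Q$ sum to zero on every frame. We show that $\varphi=0$.

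For $p,q,r\in\mathbb F$, use the frame given by
$$g=\begin{pmatrix}1&p&r\\0&1&q\\0&0&1\end{pmatrix},\qquad
g^{-1}=\begin{pmatrix}1&p&pq+r\\0&1&q\\0&0&1\end{pmatrix}.$$
Its three vertices depend only on $(p,pq+r)$, $(p,q)$ and $(q,r)$, respectively. Denoting the values of $\varphi$ on them by $\varphi_1,\varphi_2,\varphi_3$, we have
$$\varphi_1(p,pq+r)+\varphi_2(p,q)+\varphi_3(q,r)=0.$$
Set $A_p=\varphi_1(p,1)-\varphi_1(p,0)$ and $A_q'=\varphi_3(q,1)-\varphi_3(q,0)$. Subtracting the equations for $r=1$ and $r=0$ gives
$$(-1)^{pq}A_p+A_q'=0.$$
The three cases with $pq=0$ give $A_0=A_1=-A_0'=-A_1'$. The fourth gives $A_1=A_1'$. Hence $A_0=0$. In other words, $\varphi(x,w)=\varphi(x,w')$ for
$$x=(1,0,0)^{\mathsf T},\qquad w=(1,0,0),\qquad w'=(1,0,1).$$

Changes of basis are automorphisms of $K$, and any two distinct vertices with the same $x$ can be brought to this form. So $\varphi(x,w)$ does not depend on $w$. Applying the automorphism $(x,w)\mapsto(w^{\mathsf T},x^{\mathsf T})$ shows that it does not depend on $x$ when $w$ is fixed.

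Any two nonzero vectors $x,x'\in\mathbb F^3$ admit a $w$ with $wx=wx'=1$. Thus $\varphi$ is constant, and therefore zero. ∎

### 5.2 The reduction

Fix a frame $B_0$ and name its vertices $0,1,2$. The solutions of $\psi$ are then words in $\{0,1\}^n\subset B_0^n$.

Our system $\Phi$ has variables $a_{j,e}$ for $j\in[n]$ and $e\in V(K)$, and *marks* $m_1,\dots,m_n$. Each context comes with a sequence of frames $(B_1,\dots,B_n)$, and contains the variables $a_{j,e}$ with $e\in B_j$. It imposes the condition that, for each $j$, exactly one of these variables is $1$. They then *spell* a word $y\in B_1\times\dots\times B_n$.

There are two kinds of context.

- For each $i\in[n]$ and each frame $B$, the context $\kappa(i,B)$ has $B_i=B$ and $B_j=B_0$ for $j\ne i$. It also contains $m_i$, and imposes no further condition.
- The context $\kappa_0$ has $B_j=B_0$ for all $j$, and contains all the marks. It imposes three further conditions. If $y$ is a solution of $\psi$, then $m_1=\dots=m_n$. If $y=s$, then $m_1=1$. If $y=t$, then $m_1=0$.

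The conditions of each context are checked by a Boolean circuit of polynomial size and fan-in two. Add a variable for each gate, belonging to that context only. Add the usual clauses saying that each gate is evaluated correctly and that the output is $1$.

Each clause has at most three variables, including a gate variable. Thus an assignment is valid on a context exactly when it meets that context's conditions and gives its gates their correct values.

Let $\nu\ge n$ be the total number of variables. Put
$$\ell=nk_\Phi,\qquad G=G_\Phi+\ell K,\qquad k=k_\Phi+3\ell,$$
where $\ell K$ is the disjoint union of $\ell$ copies of $K$. The construction takes polynomial time, and
$$\Theta(G)\le\mathcal H(G)\le\mathcal H(G_\Phi)+3\ell\le k.\tag{5}$$

### 5.3 Disconnected instances

**Lemma 8.** *If $s$ and $t$ are not connected, then $\Theta(G)=\mathcal H(G)=k$.*

**Proof.** Let $\Gamma$ be the set of solutions connected to $s$. For each context $\kappa$ and each of the $3^n$ words $y$ in its product of frames, define an assignment $a^{\kappa,y}$ on $\kappa$ as follows.

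- Its variables $a_{j,e}$ spell $y$.
- A mark $m_i\in\kappa$ equals $1$ exactly when some word of $\Gamma$ agrees with $y$ outside coordinate $i$.
- Its gate variables have their correct values.

If $y$ is a solution, every mark equals $\mathbf 1[y\in\Gamma]$. Since $s\in\Gamma$ and $t\notin\Gamma$, all these assignments are valid.

*Claim.* If $y_j$ and $y_j'$ are equal or adjacent in $K$ for every $j$, then $a^{\kappa,y}$ and $a^{\kappa',y'}$ agree on their common variables.

Two vertices of one frame that are equal or adjacent must be equal. So if $\kappa=\kappa'$, then $y=y'$ and the claim holds. Otherwise there are two kinds of common variable.

- If $a_{j,e}$ is common, then $e$ belongs to the $j$-th frame of both contexts. Hence $y_j=e$ if and only if $y_j'=e$.
- If $m_i$ is common, both contexts use $B_0$ outside coordinate $i$. Hence $y$ and $y'$ agree there, and give the same value of $m_i$.

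This proves the claim.

Choose a context $\kappa_S\supseteq S$ for each small set $S$. Consider the $k_\Phi3^n$ vertices
$$\big((S,\ a^{\kappa_S,y}|_S),\ y\big)$$
of $G_\Phi\boxtimes K^n$, where $y$ ranges over the product of frames of $\kappa_S$. Suppose that two of them are equal or adjacent in every coordinate. By the claim, their first coordinates are not adjacent, so they are equal. They therefore have the same $S$, the same context, and the same word. Thus these vertices form an independent set, and
$$\alpha(G_\Phi\boxtimes K^n)\ge k_\Phi3^n.$$

Since $\alpha(K)\ge3$, it follows that
$$\alpha(G_\Phi^j\boxtimes K^{M-j})\ge k_\Phi^j3^{M-j}\qquad\text{whenever }j\le M/(n+1).$$
The strong product distributes over disjoint unions, so
$$\alpha(G^M)\ge\sum_{j\le M/(n+1)}\binom Mjk_\Phi^j(3\ell)^{M-j}
=k^M\Pr\Big[Z\le\frac M{n+1}\Big].$$
Here $Z$ is binomial with $M$ trials and success probability $k_\Phi/k=1/(3n+1)$. By Markov's inequality, the probability is at least $1-\frac{n+1}{3n+1}\ge\frac12$.

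Taking $M$-th roots and letting $M\to\infty$ gives $\Theta(G)\ge k$. Now apply (5). ∎

### 5.4 Connected instances

**Lemma 9.** *If $s$ and $t$ are connected, then $\Phi$ has a refutation of length $2^{O(\nu)}$.*

**Proof.** In this proof, treat the Boolean variables as integers. For integer-valued functions on $\mathbb F^X$, write $f\equiv g$ if $f-g$ is a sum of elementary functions. This relation is preserved by integer linear combinations.

Call a congruence *basic* if $f-g$ depends only on one context and vanishes on that context's valid assignments. In that case $f-g$ is a sum of at most $2^\nu\max|f-g|$ elementary functions.

For $y\in B_0^n$, put $I_y=\prod_ja_{j,y_j}$. Suppose $y,y'\in B_0^n$ differ only in coordinate $i$. Let $\mu$ be either $\prod_{j\ne i}a_{j,y_j}$ or $m_i\prod_{j\ne i}a_{j,y_j}$. For each frame $B$, the context $\kappa(i,B)$ gives the basic congruence
$$\mu\sum_{e\in B}a_{i,e}\equiv\mu.$$
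Combine these using the coefficients from Lemma 7 for the vertices $y_i,y_i'$. We obtain
$$cI_y\equiv cI_{y'},\qquad cI_ym_i\equiv cI_{y'}m_i.\tag{6}$$

The context $\kappa_0$ gives the basic congruences
$$\sum_{y\in B_0^n}I_y\equiv1,\qquad I_sm_1\equiv I_s,\qquad I_tm_1\equiv0,$$
and also $I_ym_i\equiv I_ym_1$ for every solution $y$ and every $i$.

The first congruence in (6), applied at most $n$ times, gives $cI_y\equiv cI_s$ for every $y\in B_0^n$. The second, applied along a simple path of solutions from $s$ to $t$ and combined with $I_ym_i\equiv I_ym_1$, gives $cI_sm_1\equiv cI_tm_1$. Therefore
$$c\equiv c\sum_yI_y\equiv c3^nI_s\equiv c3^nI_sm_1\equiv c3^nI_tm_1\equiv0.$$

The path has fewer than $2^n$ steps, and the coefficients in Lemma 7 are constants. So the derivation uses $2^{O(n)}$ basic congruences, counted with multiplicity. In each one, $|f-g|\le3^n$. Hence the positive constant $c$ is a sum of $2^{O(\nu)}$ elementary functions. ∎

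For connected instances, Lemma 9, Theorem 3 and (5) give
$$\Theta(G)\le\mathcal H(G)\le k-2^{-c_1\nu}$$
for an absolute constant $c_1$. For disconnected instances, Lemma 8 gives $\Theta(G)=\mathcal H(G)=k$.

Finally, add polynomially many isolated vertices so that $N^\varepsilon\ge c_1\nu$, and increase $k$ by the number added. Both cases are preserved, because $\Theta$ is superadditive and $\mathcal H$ is subadditive. This proves Theorem 1. ∎
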